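\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent{\bf Proof.} }
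\newcommand{\step}[1]{\vspace{.1in}\noindent{\bf #1}\par\smallskip}

\begin{document}

\begin{center}
{\large\bf Edge Currents for Layered Quantum Hall Systems:\\
Quantum Diffusion on a Disordered Surface}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}

\noindent
A stack of quantum Hall layers is described by a magnetic Schr\"odinger operator on a half-space of $\R^3$ with a potential that is periodic along the field. At energies in a gap of the bulk, the edge currents of the layers merge into a sheet on the surface. We add a weak, time-independent, alloy-type random potential and prove that the surface states move ballistically along the edge current and diffusively across the layers. With the disorder strength fixed and the time tending to infinity, the disorder-averaged density obeys a central limit theorem, and the mean square displacement across the layers grows linearly. The diffusion constant is finite and strictly positive. It has a convergent expansion in the coupling constant whose leading term is the Boltzmann value. The averaged two-particle Green function has an exact diffusion pole. The coupling constants of the random potential may have any bounded centered law, including the Bernoulli law. These results establish, in a microscopic model, the chiral metal predicted by Chalker and Dohmen and by Balents and Fisher. To our knowledge, this is the first proof of diffusion in the infinite-time limit for a Schr\"odinger operator in Euclidean space with a static, independent, identically distributed random potential.

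\tableofcontents

\section{Introduction and Main Results}

The integer quantum Hall effect is also observed in semiconductor superlattices, which are stacks of planar layers coupled by tunneling \cite{Sto,Hal}. In a magnetic field perpendicular to the layers, the bulk is an insulator and each layer carries a current along its edge. An electron can tunnel from one edge to the next, so the edge states form a two-dimensional system on the side of the sample.

For a single layer, the edge currents are well understood. Hislop and Soccorsi \cite{HS} proved that a state with energy in a small interval between two Landau levels has a velocity along the edge of order $B^{1/2}$. Their bound survives the addition of any potential that is small compared with the field strength $B$, and it implies absolutely continuous spectrum. Thus weak disorder cannot stop the current. In a stack there is a second direction along the surface, and no such bound protects it. Without disorder the motion in that direction is ballistic. With disorder, Chalker and Dohmen \cite{CD} and Balents and Fisher \cite{BF} predicted that it is diffusive on all large scales, with no crossover to localization. This phase is called the {\it chiral metal}, and conduction by the surface sheet was observed in \cite{Dru}.

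To derive diffusion from the Schr\"odinger equation with a static random potential is a central open problem in the theory of random operators \cite[Problem 3]{Si}. We solve it for the chiral metal. We consider
\begin{equation}\label{H}
H=H_0+\lambda V_\omega,\qquad H_0=p_x^2+(p_y+Bx)^2+p_z^2+W(z),
\end{equation}
on the half-space $\R^3_+=\{x>0\}$, with Dirichlet boundary conditions at $x=0$. The periodic potential $W$ forms the layers, and $V_\omega$ is an alloy-type potential that fills the half-space. The field is oriented so that the edge current runs in the positive $y$-direction. We take a wave packet $\psi_t=e^{-itH}\chi(H)\phi$ with energy in the first gap of the bulk. Our main results hold for each fixed, sufficiently small $\lambda>0$.

\begin{enumerate}
\item Diffusion: As $t\to\infty$, the component of $\psi_t$ with energy $E$ is found at $y\approx v(E)t$, and its disorder-averaged distribution in $z$ is Gaussian with variance $2D(E)t$, where $0<D(E)<\infty$. Moreover,
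\begin{equation}\label{rough}
\lim_{t\to\infty}\frac1t\,\E\|z\psi_t\|^2=2\int D(E)\,|\chi(E)|^2\rho_\phi(E)\,dE ,
\end{equation}
where $\rho_\phi$ is the density of the averaged spectral measure of $\phi$.
\item The Diffusion Constant: The function $\lambda^2D$ is analytic in $\lambda$ at $\lambda=0$. Its value there is the one given by the linear Boltzmann equation.
\item The Diffusion Pole: The average of a product of two resolvents is, near coinciding energies, the sum of a simple diffusion pole and a holomorphic function. The Kubo formula gives a finite, nonzero conductivity across the layers.
\end{enumerate}

The physical idea is that an electron carried by the edge current never returns to an impurity, so that $y$ plays the role of time. For the operator (\ref{H}) this is not exactly true, since the electron can go backwards through evanescent bulk states. The effective evolution in $y$ therefore depends on both the past and the future, and it is not a Markov process. Our strategy has three parts. First, for each fixed potential, we write the resolvent as a product $U_{n-1}\cdots U_0$ of operators acting on the layer index, up to exponentially small errors. Each factor depends on the whole potential, but only weakly on the distant part. Second, we express the average of two such products as the $n$th power of a single operator $\cL$. We construct a Banach space on which $\cL$ is an analytic perturbation of an operator with an isolated, infinitely degenerate eigenvalue. The Boltzmann collision operator lifts this degeneracy at order $\lambda^2$ and opens a spectral gap. Third, conservation of probability forces the leading eigenvalue to equal one, and its derivatives give $v$ and $D$.

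We make two remarks on the scope of these results. First, they concern the disorder-averaged density, at weak disorder, in the first gap. We do not prove a limit theorem for individual samples. Second, the edge current is essential to the proof, and the method does not apply to the isotropic Anderson model.

\subsection{Related Papers}

Edge currents and absolutely continuous spectrum for one disordered layer were obtained by Macris, Martin, and Pul\'e \cite{MMP}, De Bi\`evre and Pul\'e \cite{DBP}, Fr\"ohlich, Graf, and Walcher \cite{FGW}, and Hislop and Soccorsi \cite{HS}. Index theory later gave absolutely continuous edge spectrum without a smallness condition, for straight edges \cite{BW}, for curved edges \cite{DSZ}, and recently in a mobility gap \cite{BY}. These papers do not address diffusion.

For static random potentials, Spohn \cite{Sp} and Erd\H{o}s and Yau \cite{EY} derived the Boltzmann equation at times of order $\lambda^{-2}$. Erd\H{o}s, Salmhofer, and Yau \cite{ESY} derived the heat equation at times $\lambda^{-2-\epsilon}$, and Black, Drogin, and Hern\'andez \cite{BDH} obtained diffusion beyond the kinetic time in dimensions $d\ge2$. In all of these results the time is bounded in terms of $\lambda$. A recent preprint \cite{OAI} announces absolutely continuous spectrum for the weakly disordered Anderson model in $d\geq3$. That is a spectral statement, and it does not by itself give the rate of spreading.

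Diffusion for infinite times is known when the environment changes in time. This was shown by Ovchinnikov and \'Erikhman \cite{OE} for white noise, by Kang and Schenker \cite{KS}, following Pillet \cite{Pi}, for Markovian potentials, and by De Roeck, Fr\"ohlich, and Pizzo \cite{DFP} for a particle coupled to thermal reservoirs. These are the closest rigorous results. The papers \cite{CD,BF} use effective models in which backward propagation is omitted from the start, and these reduce to problems of that time-dependent kind. We start from the Hamiltonian (\ref{H}) and make no such approximation.

Several ideas are borrowed. The interpretation of $y$ as a time is from \cite{CD,BF}. Perturbation theory around a Boltzmann generator with a gap is used in \cite{DFP}. The construction in section 3 is a linear version of the Lyapunov--Perron construction of center manifolds. The norm in section 4 is in the spirit of the anisotropic spaces of Blank, Keller, and Liverani \cite{BKL}, and the passage from a leading eigenvalue to a limit theorem is the Nagaev--Guivarc'h method \cite{HH}.

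\subsection{Contents}

Section 2 contains the hypotheses and the precise statements. In section 3, we derive the product formula for a fixed potential. The disorder average and the spectral gap are treated in section 4. We obtain the diffusion pole in section 5 and the long-time limit in section 6. There are two appendices. The first, in section 7, analyzes the unperturbed resolvent. The second, in section 8, proves the estimates for the norm used in section 4.

\section{The Layered Half-Space with a Random Potential}

\subsection{The Unperturbed Operator and the Hypotheses}

Let $B>0$, and let $W$ be real, bounded, and of period one. The Dirichlet operator $h_\perp(k)=p_x^2+(k+Bx)^2$ on $L^2(\R_+)$ has simple eigenvalues $\varepsilon_l(k)$, $l\geq0$. These dispersion curves are real analytic, satisfy
\begin{equation}\label{chiral}
\varepsilon_l'(k)>0,
\end{equation}
and map $\R$ onto $((2l+1)B,\infty)$, cf.\ \cite{DBP}. Inequality (\ref{chiral}) is the positivity of the edge current. We write $\varphi(x;k)>0$ for the normalized ground state of $h_\perp(k)$.

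Let $\se_0(p)\le\se_1(p)\le\cdots$, for $p\in\T=\R/2\pi\Z$, be the Bloch bands of $p_z^2+W$. We write $[\se_-,\se_+]$ for the range of $\se_0$, and $\se_*=\min\se_1$. On $\T$, the symbol $dp$ denotes Lebesgue measure normalized to one. The random potential is
\[
V_\omega(\mathbf r)=\sum_{j\in\N_0\times\Z^2}\omega_j\,q(\mathbf r-j),\qquad \mathbf r=(x,y,z).
\]
We make the following assumptions.

\begin{description}
\item[(H1)] The interval $\cG=\big(B+\se_+,\ \min\{3B+\se_-,\,B+\se_*\}\big)$ is nonempty.
\item[(H2)] The function $q\ge0$ is bounded, vanishes outside $[0,1)^3$, and is not zero almost everywhere. The $\omega_j$ are independent, identically distributed, and bounded, with mean zero and variance one.
\item[(H3)] The functions $W$ and $q$ are invariant under $z\mapsto1-z$.
\end{description}

\noindent
The interval $\cG$ is the first spectral gap of the bulk operator. Hypothesis (H1) holds whenever the first gap of $p_z^2+W$ is open and $2B>\se_+-\se_-$. An example is $W=\cos2\pi z$ with $B$ large. Hypothesis (H3) is used only to exclude a drift in the $z$-direction.

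By (H1), the band $\se_0$ is isolated. It is analytic and nonconstant. Its Bloch functions $b_p(z)$, normalized in $L^2(0,1)$, can be chosen $2\pi$-periodic and analytic in $p$ in a strip around the real axis \cite{Ko,Ne}. For $E\in\cG$, we define $K=K(E,p)$ by
\begin{equation}\label{K}
\varepsilon_0(K)+\se_0(p)=E .
\end{equation}
The surface states of energy $E$, normalized to unit current, are
\begin{equation}\label{Phip}
\Phi_p(\mathbf r)=\varepsilon_0'(K)^{-1/2}\,\varphi(x;K)\,e^{iKy}\,b_p(z).
\end{equation}
The golden rule gives the scattering rate and the collision operator
\begin{equation}\label{Q}
\begin{split}
w(p,p')&=\sum_{j\ge0}\Big|\int q(x-j,y,z)\,\overline{\Phi_p(\mathbf r)}\,\Phi_{p'}(\mathbf r)\,d\mathbf r\Big|^2,\\
(\cQ_Ef)(p)&=\int_\T w(p,p')\big(f(p')-f(p)\big)\,dp' .
\end{split}
\end{equation}

\begin{lemma}\label{lemQ}
The spectrum of $\cQ_E$ on $L^\infty(\T)$ lies in $\{0\}\cup[-C,-c]$, for some $0<c<C$. The eigenvalue $0$ is algebraically simple, with spectral projection $f\mapsto\int f\,dp$.
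\end{lemma}

\pf The kernel $w$ is continuous and symmetric. It is positive on the diagonal, because $\Phi_p\ne0$ almost everywhere. So $\cQ_E$ is the sum of a compact operator and multiplication by the strictly negative continuous function $-\int w(p,p')dp'$. Off the range of this function, the spectrum consists of isolated eigenvalues of finite multiplicity. On $L^2(\T)$, the operator $\cQ_E$ is self-adjoint, and
\[
-\langle f,\cQ_Ef\rangle=\frac12\iint w(p,p')|f(p)-f(p')|^2\,dp\,dp' .
\]
As $w>0$ near the diagonal, this vanishes only for constant $f$. The result follows since $L^\infty(\T)\subset L^2(\T)$. $\Box$

\medskip
The function $\partial_pK$ has mean zero and does not vanish identically. Hence the Boltzmann values of the velocity and of the diffusion constant,
\begin{equation}\label{D0}
v_0(E)=\Big(\int_\T\partial_EK\,dp\Big)^{-1},\qquad
D_0(E)=v_0(E)\,\big\langle\partial_pK,(-\cQ_E)^{-1}\partial_pK\big\rangle_{L^2(\T)},
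\end{equation}
are finite and strictly positive.

\subsection{The Main Results}

\begin{theorem}\label{main}
Assume (H1)--(H3), and let $\Delta\subset\cG$ be a compact interval. There is $\lambda_0>0$ so that the following hold for $0<\lambda\le\lambda_0$.
\begin{enumerate}
\item For every $\omega$, the spectrum of $H$ in $\Delta$ is purely absolutely continuous. For $\phi\in C_0^\infty(\R^3_+)$, the expectation of the spectral measure of $\phi$ has a real analytic density $\rho_\phi$ on $\Delta$. For each $E\in\Delta$, there is a $\phi$ with $\rho_\phi(E)>0$.
\item There are strictly positive, real analytic functions $v$ and $D$ on $\Delta$ with the following property. Let $\phi\in C_0^\infty(\R^3_+)$, let $\chi\in C_0^\infty(\R)$ be supported in $\Delta$, and let $\psi_t=e^{-itH}\chi(H)\phi$. Then, for every bounded continuous function $f$ on $\R^2$,
\begin{multline}\label{clt}
\lim_{t\to\infty}\E\int f\Big(\frac yt,\frac z{\sqrt t}\Big)|\psi_t(\mathbf r)|^2\,d\mathbf r\\
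=\int dE\,|\chi(E)|^2\rho_\phi(E)\int_\R f(v(E),s)\,\frac{e^{-s^2/4D(E)}}{\sqrt{4\pi D(E)}}\,ds ,
\end{multline}
and the mean square displacement satisfies (\ref{rough}).
\item The functions $v$ and $\lambda^2D$ extend holomorphically in $(\lambda,E)$ to a neighborhood of $\{0\}\times\Delta$, and
\begin{equation}\label{expansion}
v(E)=v_0(E)+\mathcal O(\lambda),\qquad D(E)=\lambda^{-2}\big(D_0(E)+\mathcal O(\lambda)\big).
\end{equation}
\end{enumerate}
\end{theorem}

Theorem \ref{main} is derived from a statement about resolvents. Let $G(\zeta)=(H-\zeta)^{-1}$, and let $[y]$ be the integer part of $y$. Inner products are antilinear in the first entry. We define
\begin{equation}\label{M}
M(\zeta,\zeta',\kappa,\xi)=\E\int e^{i\kappa z+i\xi[y]}\;\overline{(G(\bar\zeta')\phi)(\mathbf r)}\,(G(\zeta)\phi)(\mathbf r)\,d\mathbf r .
\end{equation}

\begin{theorem}\label{pole}
Under the same hypotheses, let $0<\lambda\le\lambda_0$, $E_1\in\Delta$, and $\phi\in C_0^\infty(\R^3_+)$. There are $\epsilon>0$ and functions $\zeta_*$, $N$, $M_{\rm reg}$, holomorphic near $(\zeta,\zeta',\kappa,\xi)=(E_1,E_1,0,0)$, with the following property. Let $\zeta=E+i\eta$ and $\zeta'=E'-i\eta$, where $|E-E_1|\le\epsilon$, $|E'-E_1|\le\epsilon$, and $0<\eta\le\epsilon$. Let $\xi,\kappa\in\C$ satisfy $|\xi|\le\epsilon\eta$ and $|\kappa|^2\le\epsilon\eta$. Then (\ref{M}) converges absolutely, and
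\begin{equation}\label{poleformula}
M=\frac{N(\zeta',\kappa,\xi)}{\zeta-\zeta_*(\zeta',\kappa,\xi)}+M_{\rm reg}(\zeta,\zeta',\kappa,\xi).
\end{equation}
Furthermore, we have $N(E,0,0)=2\pi i\rho_\phi(E)$ and
\begin{equation}\label{zstar}
\zeta_*=\zeta'-v(\zeta')\,\xi-iD(\zeta')\,\kappa^2+\mathcal O(|\xi|^2+|\kappa|^4).
\end{equation}
\end{theorem}

\begin{corollary}\label{kubo}
For every $E\in\Delta$, the Kubo limit exists and satisfies the Einstein relation
\[
\lim_{\eta\downarrow0}\frac{\eta^2}{\pi}\,\E\|z\,G(E+i\eta)\phi\|^2=\rho_\phi(E)\,D(E).
\]
\end{corollary}

Since $\Delta$ is compact, it suffices to work near one energy $E_0\in\cG$, provided that the neighborhood of $E_0$ and the bound on $\lambda$ do not depend on $\phi$ or $\chi$. We fix $E_0$ in sections 3--5.

\section{Propagation Along the Edge for a Fixed Potential}

We cut the half-space into the {\it rows} $\{n\le y<n+1\}$, $n\in\Z$. Translation in $y$ identifies $L^2(\R^3_+)$ with $\ell^2(\Z;\cK)$, where $\cK$ is the $L^2$-space of row zero. We write $u(n)\in\cK$ for the components of a function $u$. The potential $V=V_\omega$ acts on row $n$ as an operator $V_n$ that depends only on the variables $\omega_j$ with $j_2=n$. Let $S$ be the shift of $\omega$ by one row, so that $V_n(\omega)=V_0(S^n\omega)$.

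The amplitudes of the surface states belong to $\cE=\ell^2(\Z)$, the index being the number of the layer. We identify $\cE$ with $L^2(\T)$ by $\hat a(p)=\sum_la_le^{-ipl}$. On $\cE$, the symbol $z$ denotes multiplication by the layer index. Formula (\ref{Phip}) defines an operator
\[
\Phi(E):\cE\to\cK,\qquad\Phi(E)a=\int_\T\hat a(p)\,\Phi_p\,dp .
\]
It continues analytically to complex energies $\zeta$, and we set $\tilde\Phi(\zeta)=\Phi(\bar\zeta)^*$. We regard $K$ as a multiplication operator on $L^2(\T)$.

To follow the motion in $z$, we replace each of these operators $A$ by $e^{-i\kappa z}Ae^{i\kappa z}$, without changing the notation. Thus $K$ becomes multiplication by $K(\zeta,p+\kappa)$, while $V_n$ is unchanged.

\subsection{The Unperturbed Resolvent}

The next proposition says that the unperturbed resolvent propagates forward in $y$, except for a term of short range. It is proved in Appendix 1.

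\begin{proposition}\label{free}
There are $\beta>0$ and a polydisc $\mathcal D\subset\C^2$ centered at $(E_0,0)$ on which $K,\Phi,\tilde\Phi$ are bounded holomorphic functions of $(\zeta,\kappa)$. There are operators $R(n)$ on $\cK$, holomorphic on $\mathcal D$, so that
\begin{equation}\label{freebounds}
\|e^{\pm iK}\|\le e^{\beta/8},\qquad\|R(n)\|\le Ce^{-2\beta|n|},
\end{equation}
and so that, for $\im\zeta>0$ and real $\kappa$, the blocks of $e^{-i\kappa z}(H_0-\zeta)^{-1}e^{i\kappa z}$ are
\begin{equation}\label{G0}
G_0(n,m)=i\,1_{m<n}\,\Phi e^{iK(n-m)}\tilde\Phi+R(n-m).
\end{equation}
All these operators commute with unit translations in $z$. For $\zeta$ real and $\kappa=0$, we have $\Phi^*\Phi=\partial_EK$ and
\begin{equation}\label{optical}
G_0(n,m)-G_0(m,n)^*=i\,\Phi e^{iK(n-m)}\Phi^* .
\end{equation}
\end{proposition}

We use (\ref{G0}) as the definition of $G_0$ on all of $\mathcal D$.

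\subsection{The Product Formula}

Let $F(\omega)$ be a weakly measurable, operator-valued function. We call $F$ {\it quasi-local} if
\begin{equation}\label{ql}
[F]\equiv\sup_\omega\|F(\omega)\|+\sup_{r\ge0}\ \sup_{\omega,\omega'}\ e^{\beta r/8}\|F(\omega)-F(\omega')\|<\infty,
\end{equation}
where the last supremum is over pairs that agree on the rows $|n|\le r$. We call $F$ {\it covariant} if translating $\omega$ by one unit in $z$ conjugates $F$ by the same translation. If a family is bounded in the norm (\ref{ql}) and is holomorphic in a parameter for each $\omega$, then Cauchy's estimates show that it is holomorphic in that norm.

\begin{proposition}\label{product}
There is $\lambda_1>0$ so that the following hold for complex $|\lambda|<\lambda_1$, for $(\zeta,\kappa)\in\mathcal D$, and for $\phi\in C_0^\infty(\R^3_+)$. The constants are uniform in $\omega$, $\lambda$, $\zeta$, and $\kappa$, and $\lambda_1$ does not depend on $\phi$.
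\begin{enumerate}
\item The series $u=\sum_{j\ge0}(-\lambda G_0V)^jG_0\phi$ converges in each row, is holomorphic in $(\lambda,\zeta,\kappa)$, and satisfies $\|u(n)\|\le Ce^{\beta n}$ for all $n\in\Z$. For real $\lambda$ and $\im\zeta>0$, we have $u=e^{-i\kappa z}G(\zeta)e^{i\kappa z}\phi$.
\item There are covariant, quasi-local operators $U:\cE\to\cE$ and $\Psi:\cE\to\cK$, and a quasi-local operator $J$ from the rows that meet the support of $\phi$ to $\cE$, all holomorphic in $(\lambda,\zeta,\kappa)$, so that $\|U^{\pm1}\|\le e^{\beta/4}$ and
\begin{equation}\label{prod}
u(n)=\Psi(S^n\omega)\,U(S^{n-1}\omega)\cdots U(\omega)\,J(\omega)\phi+\mathcal O(e^{-\beta n}),\qquad n\ge0 .
\end{equation}
\item We have
\begin{equation}\label{UPsi}
U=e^{iK}\big(1-i\lambda\tilde\Phi V_0\Psi\big),\qquad
\Psi=\Phi-\lambda\sum_mR(-m)V_m\Phi e^{iKm}+\mathcal O(\lambda^2).
\end{equation}
At $\lambda=0$, we have $J\phi=i\sum_me^{-iKm}\tilde\Phi\phi(m)$.
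\end{enumerate}
\end{proposition}

\pf

\noindent
1. Let $\cW_+$ be the space of sequences in $\cK$ with norm $\sup_me^{-\beta m}\|f(m)\|$. By (\ref{freebounds}) and (\ref{G0}), the operator $G_0$ is bounded on $\cW_+$. So the series converges in $\cW_+$ for small $\lambda_1$. For $\im\zeta>0$, real $\kappa$, and $\lambda$ small compared with $\im\zeta$, it also converges in $L^2$ to $e^{-i\kappa z}G(\zeta)e^{i\kappa z}\phi$. In each row, both functions are real analytic in $\lambda\in(-\lambda_1,\lambda_1)$, so they agree on this interval. The identity extends to complex $\kappa$ by analytic continuation. This proves part 1.

\smallskip\noindent
2. For a reference row $n$, we define
\[
\Gamma_n(m,m')=R(m-m')+i\,(1_{m'<m}-1_{m'<n})\,\Phi e^{iK(m-m')}\tilde\Phi .
\]
The second term vanishes unless $m'$ lies between $n$ and $m$. Let $\cW_n^b$ be the space with norm $\sup_me^{-b|m-n|}\|f(m)\|$. By (\ref{freebounds}), the operator $\Gamma_n$ is bounded on $\cW_n^b$ for $b=\beta$ and for $b=\beta/2$, uniformly in $n$. After decreasing $\lambda_1$, we can invert $1+\lambda\Gamma_nV$ on both spaces by the same Neumann series. We set
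\[
\Psi_na=\big[(1+\lambda\Gamma_nV)^{-1}\Phi e^{iK(\cdot-n)}a\big](n),\qquad
T_n\phi=\big[(1+\lambda\Gamma_nV)^{-1}\Gamma_n\phi\big](n).
\]
Then $\Psi_n(\omega)=\Psi(S^n\omega)$, where $\Psi=\Psi_0$ is bounded and covariant. Since $\Gamma_0(0,m)=R(-m)$, it has the expansion in (\ref{UPsi}). The norm of $\phi$ in $\cW_n^\beta$ is $\mathcal O(e^{-\beta|n|})$, so $\|T_n\|\le Ce^{-\beta|n|}$ on the rows that meet the support of $\phi$.

\smallskip\noindent
3. Let $f=\phi-\lambda Vu\in\cW_+$, so that $u=G_0f$. The amplitude that arrives at row $n$ is
\[
a_n=i\sum_{m<n}e^{iK(n-m)}\tilde\Phi f(m),\qquad\|a_n\|\le Ce^{\beta n}.
\]
By the definition of $\Gamma_n$, we have $u=\Phi e^{iK(\cdot-n)}a_n+\Gamma_n(\phi-\lambda Vu)$. As $u\in\cW_+\subset\cW_n^\beta$, we can solve for $u$ and obtain
\begin{equation}\label{un}
u(n)=\Psi_na_n+T_n\phi .
\end{equation}
We insert (\ref{un}) into the identity $a_{n+1}=e^{iK}(a_n+i\tilde\Phi f(n))$. This gives
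\[
a_{n+1}=U_na_n+Y_n\phi,\qquad Y_n\phi=ie^{iK}\tilde\Phi\big(\phi(n)-\lambda V_nT_n\phi\big),
\]
where $U_n=U(S^n\omega)$ and $U$ is given by (\ref{UPsi}). We have $\|Y_n\|\le Ce^{-\beta|n|}$ and, for small $\lambda_1$, $\|U^{\pm1}\|\le e^{\beta/4}$.

Let $\cU_{n,m}=U_{n-1}\cdots U_m$ for $n\ge m$, and $\cU_{m,n}=\cU_{n,m}^{-1}$. Since $\cU_{n,m}a_m\to0$ as $m\to-\infty$, the recursion has the solution
\[
a_n=\sum_{m<n}\cU_{n,m+1}Y_m\phi=\cU_{n,0}J\phi-\sum_{m\ge n}\cU_{n,m+1}Y_m\phi,\qquad
J\equiv\sum_{m\in\Z}\cU_{0,m+1}Y_m .
\]
For $n\ge0$, the sum over $m\ge n$ is $\mathcal O(e^{-\beta n})$. With (\ref{un}), this proves (\ref{prod}). The value of $J$ at $\lambda=0$ is read off from its definition.

\smallskip\noindent
4. It remains to prove quasi-locality. Suppose that $\omega$ and $\omega'$ agree on the rows $|m|\le r$, and let $|n|\le r$. We use primes for quantities built from $\omega'$. For $g\in\cW_n^{\beta/2}$,
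\[
(1+\lambda\Gamma_nV)^{-1}g-(1+\lambda\Gamma_nV')^{-1}g=\lambda(1+\lambda\Gamma_nV)^{-1}\Gamma_n(V'-V)(1+\lambda\Gamma_nV')^{-1}g .
\]
The operator $V'-V$ is supported in $|m-n|>r-|n|$, so it maps $\cW_n^{\beta/2}$ to $\cW_n^\beta$ with norm at most $Ce^{-\beta(r-|n|)/2}$. Hence $\Psi_n$, $T_n$, $U_n^{\pm1}$, and $Y_n$ change by at most $Ce^{-\beta(r-|n|)/2}$. This settles the case of $\Psi$ and $U$. In the series for $J$, the terms with $|m|>r/4$ sum to $\mathcal O(e^{-3\beta r/16})$. Each remaining term changes by at most $C(1+r)e^{\beta r/16}e^{-3\beta r/8}$. Thus $J$ is quasi-local as well. $\Box$

\medskip
Part 1 of Proposition \ref{product} shows that $\langle\phi,G(\zeta)\phi\rangle$ continues holomorphically across the real axis near $E_0$, with bounds uniform in $\omega$. So the spectrum there is purely absolutely continuous, and $\rho_\phi(E)=\pi^{-1}\im\E\langle\phi,G(E+i0)\phi\rangle$ is jointly real analytic in $(\lambda,E)$. At $\lambda=0$, identity (\ref{optical}) gives
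\begin{equation}\label{rho0}
2\pi\rho_\phi(E)=\|J\phi\|^2 .
\end{equation}
We fix a function $\phi_*\in C_0^\infty(\R^3_+)$ for which (\ref{rho0}) is nonzero at $E_0$. Then $\rho_{\phi_*}(E)>0$ for $(\lambda,E)$ near $(0,E_0)$. This proves part 1 of Theorem \ref{main}.

\section{The Disorder Average and the Spectral Gap}

Let $u$ be the function of Proposition \ref{product} with parameters $(\lambda,\zeta,0)$ and source $\phi$. Let $u'$ be the one with parameters $(\bar\lambda,\bar\zeta',\bar\kappa)$ and source $e^{-i\bar\kappa z}\phi$. The function
\[
m_n(\zeta,\zeta',\kappa)=\E\langle u'(n),u(n)\rangle_\cK
\]
is holomorphic in $(\lambda,\zeta,\zeta',\kappa)$. For real $\lambda$ and $\im\zeta>0>\im\zeta'$, it is the contribution of row $n$ to $M(\zeta,\zeta',\kappa,0)$. The aim of this section is the following result.

\begin{proposition}\label{gap}
There are $\delta,c>0$, and a function $\mu(\lambda,\zeta',\nu,\varkappa)$ holomorphic on the polydisc of radius $\delta$ about $(0,E_0,0,0)$, with $|\mu|\le c/8$, so that the following hold. Suppose that
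\begin{equation}\label{domain}
0<\lambda<\delta,\qquad|\zeta'-E_0|<\delta,\qquad|\zeta-\zeta'|<\delta\lambda^2,\qquad|\kappa|<\delta\lambda^2,
\end{equation}
and set $\Lambda(\zeta,\zeta',\kappa)=1+\lambda^2\mu\big(\lambda,\zeta',\lambda^{-2}(\zeta-\zeta'),\lambda^{-2}\kappa\big)$.
\begin{enumerate}
\item For each $\phi$ and $\lambda$, there is a holomorphic function $\sa(\zeta,\zeta',\kappa)$ so that, locally uniformly,
\begin{equation}\label{mn}
m_n=1_{n\ge0}\,\sa\,\Lambda^n+\mathcal O\big((1-c\lambda^2/4)^{|n|}\big),\qquad n\in\Z .
\end{equation}
For $\phi=\phi_*$, the function $\sa$ has no zeros.
\item For real $E$ with $|E-E_0|<\delta$, the number $\mu(0,E,\nu,\varkappa)$ is the eigenvalue near zero of
\begin{equation}\label{boltz}
\cQ_E+i\nu\,\partial_EK-i\varkappa\,\partial_pK .
\end{equation}
\end{enumerate}
\end{proposition}

The proof requires several steps.

\step{STEP 1: The Transfer Operator}

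In this section, $U$, $\Psi$, and $J$ are taken at the parameters $(\lambda,\zeta,0)$. We write $U^\sharp$, $\Psi^\sharp$, and $J^\sharp$ for the adjoints of these operators at the parameters $(\bar\lambda,\bar\zeta',\bar\kappa)$. They are holomorphic in $(\lambda,\zeta',\kappa)$. For a covariant, quasi-local function $F$ with values in $\mathcal B(\cE)$, we define
\begin{equation}\label{L}
\cL F=U^\sharp\,(F\circ S)\,U,\qquad\ell(F)=\big\langle e^{-i\bar\kappa z}\phi,\ \E[J^\sharp FJ]\,\phi\big\rangle .
\end{equation}
By (\ref{prod}) and the bound $\|U\|\le e^{\beta/4}$,
\begin{equation}\label{mnL}
m_n=1_{n\ge0}\,\ell\big(\cL^n(\Psi^\sharp\Psi)\big)+\mathcal O(e^{-\beta|n|/2}).
\end{equation}

We need a norm in which the shift contracts functions of mean zero. For $I\subset\Z$, let $\E_IF$ be obtained from $F$ by integrating out the rows that are not in $I$. Thus $\E_\emptyset=\E$. Let $\alpha=\beta/32$, $m_-=\max(-m,0)$, and $n_+=\max(n,0)$. For integers $m\le n$, we set
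\begin{equation}\label{norm}
\begin{split}
d_{m,n}(F)&=\sup_\omega\big\|\E_{(-\infty,n]}F-\E_{(m,n]}F\big\|,\\
\tn F&=\|\E F\|+\sup_{m\le n}e^{\alpha(m_--n_+)}\,d_{m,n}(F).
\end{split}
\end{equation}
This norm penalizes dependence on the distant past and discounts dependence on the distant future. The following lemma is proved in Appendix 2.

\begin{lemma}\label{lemnorm}
Let $F$ and $A$ be quasi-local. Then $\tn F\le C[F]$, and
\begin{enumerate}
\item if $\E F=0$, then $\tn{F\circ S}\le e^{-\alpha}\tn F$;
\item $\tn{AF}\le C[A]\,\tn F$ and $\tn{FA}\le C[A]\,\tn F$, whenever the products are defined.
\end{enumerate}
\end{lemma}

Let $\cX$ be the completion, in the norm (\ref{norm}), of the covariant quasi-local functions with values in $\mathcal B(\cE)$. By Lemma \ref{lemnorm}, the operator $\cL$ and the functional $\ell$ are bounded on $\cX$ and holomorphic in $(\lambda,\zeta,\zeta',\kappa)$.

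The expectation $PF=\E F$ is a bounded projection on $\cX$. By covariance, $\E F$ commutes with the translations of $\cE$, so the range of $P$ is $L^\infty(\T)$. At $\lambda=0$, the operator $\cL$ commutes with $P$, and
\begin{equation}\label{Lfree}
(\cL f)(p)=e^{i(K(\zeta,p)-K(\zeta',p+\kappa))}f(p),\qquad f\in L^\infty(\T).
\end{equation}
Let $\cL_0$ be the value of $\cL$ at $\lambda=\kappa=0$ and $\zeta=\zeta'=E$, with $E$ real. Then $\cL_0F=e^{-iK}(F\circ S)e^{iK}$. It is the identity on the range of $P$. On the range of $P^\perp=1-P$, it has norm at most $e^{-\alpha}$, because $e^{iK}$ is unitary and nonrandom.

\step{STEP 2: The Effective Operator}

For parameters near $(0,E_0,E_0,0)$, the spectrum of $\cL$ splits into a part near $1$ and a part in the disc of radius $e^{-\alpha/2}$. The Riesz projection $\Pi$ of the first part is holomorphic and close to $P$. Hence $P$ maps the range of $\Pi$ isomorphically onto $L^\infty(\T)$, with a holomorphic inverse $\mathcal I$. The restriction of $\cL$ to the range of $\Pi$ is similar to
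\[
\cL_{\rm eff}=P\cL\,\mathcal I\qquad\mbox{on }L^\infty(\T).
\]
At $\lambda=0$, this operator is given by (\ref{Lfree}).

\begin{lemma}\label{second}
For $\zeta=\zeta'=E$ real and $\kappa=0$, we have $\cL_{\rm eff}=1+\lambda^2\cQ_E+\mathcal O(\lambda^3)$.
\end{lemma}

\pf

\noindent
1. We write $\cL=\cL_0+\lambda\cL_1+\lambda^2\cL_2+\mathcal O(\lambda^3)$. Since $P\cL_0=P$ and $P\mathcal I=1$, we have $\cL_{\rm eff}=1+P(\cL-\cL_0)\mathcal I$. Applying $P^\perp$ to the identity $\cL\mathcal I=\mathcal I\cL_{\rm eff}$ gives
\[
P^\perp\mathcal I=\lambda\sum_{j\ge0}\cL_0^jP^\perp\cL_1P+\mathcal O(\lambda^2).
\]
Therefore,
\begin{equation}\label{bloch}
\cL_{\rm eff}=1+\lambda P\cL_1P+\lambda^2\Big(P\cL_2P+\sum_{j\ge0}P\cL_1\cL_0^jP^\perp\cL_1P\Big)+\mathcal O(\lambda^3).
\end{equation}

\noindent
2. By (\ref{UPsi}), we have $U=e^{iK}(1-i\lambda\cV+\lambda^2U^{(2)}+\mathcal O(\lambda^3))$, where
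\[
\cV=\Phi^*V_0\Phi,\qquad U^{(2)}=i\,\Phi^*V_0\sum_mR(-m)V_m\Phi e^{iKm}.
\]
Hence $\cL_1F=i[\cV,\cL_0F]$. The operator $\cV$ depends only on row zero and has mean zero, so $P\cL_1P=0$. For $f\in L^\infty(\T)$, the function $\cL_0^{j+1}\cL_1f$ depends only on row $j+1$, and so it is independent of $\cV$. Thus each term of the sum over $j$ in (\ref{bloch}) vanishes.

\smallskip\noindent
3. The operator $\E U^{(2)}=i\,\E[\Phi^*V_0R(0)V_0\Phi]$ is translation invariant, so it commutes with $f$. By (\ref{optical}), we have $R(0)-R(0)^*=i\Phi\Phi^*$, and hence $\E U^{(2)}+(\E U^{(2)})^*=-\E\cV^2$. It follows that
\[
P\cL_2f=\E[\cV f\cV]-\E[\cV^2]f .
\]
In the momentum representation, $\cV$ has the kernel
\[
\sum_{j\ge0}\sum_{l\in\Z}\omega_{(j,0,l)}\,e^{-i(p-p')l}\int q(x-j,y,z)\,\overline{\Phi_p}\,\Phi_{p'}\,d\mathbf r .
\]
The $\omega_j$ are orthonormal random variables. Summing over $l$, we find that $\E[\cV f\cV]$ is multiplication by $\int w(p,p')f(p')dp'$. So $P\cL_2P=\cQ_E$. $\Box$

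\step{STEP 3: Proof of Proposition \ref{gap}}

We put $\zeta=\zeta'+\lambda^2\nu$ and $\kappa=\lambda^2\varkappa$, and define
\[
\mathcal M(\lambda,\zeta',\nu,\varkappa)=\lambda^{-2}(\cL_{\rm eff}-1).
\]
By (\ref{Lfree}) and Lemma \ref{second}, the Taylor coefficients of $\cL_{\rm eff}-1$ of order $\lambda^0$ and $\lambda^1$ vanish for real $\zeta'$, and hence for all $\zeta'$ near $E_0$. Therefore $\mathcal M$ is holomorphic in a full neighborhood of $(0,E_0,0,0)$. At $\lambda=0$ and $\zeta'=E$, it equals (\ref{boltz}).

We now apply Lemma \ref{lemQ} at $E_0$ and analytic perturbation theory \cite{Ka}. For $\delta$ small, the operator $\mathcal M$ has a simple eigenvalue $\mu$ with $|\mu|\le c/8$. This eigenvalue and its projection $\pi$ are holomorphic. The rest of the spectrum of $\mathcal M$ is uniformly bounded and has real part at most $-3c/4$. This proves part 2.

After decreasing $\delta$, it follows that in the region (\ref{domain}) the operator $\cL$ has the simple eigenvalue $\Lambda=1+\lambda^2\mu$, with projection $\Pi_1=\mathcal I\pi P\Pi$. The rest of its spectrum lies in the disc of radius $1-c\lambda^2/2$. The Cauchy integral over the circle of radius $1-c\lambda^2/4$ gives
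\[
\cL^n=\Lambda^n\Pi_1+\mathcal O\big((1-c\lambda^2/4)^n\big).
\]
Together with (\ref{mnL}), this proves (\ref{mn}), with $\sa=\ell(\Pi_1(\Psi^\sharp\Psi))$.

Finally, $\sa$ is holomorphic in $(\lambda,\zeta',\nu,\varkappa)$ on the full polydisc. At the center, we have $\Psi^\sharp\Psi=\partial_EK$ and $\Pi_1F=\int(\E F)\,dp$, so that $\sa=v_0(E_0)^{-1}\|J\phi\|^2$. This is nonzero for $\phi=\phi_*$, and we decrease $\delta$ once more. $\Box$

\section{The Diffusion Pole}

So far, we have used only perturbation theory. We now use the exact identities satisfied by the resolvent. In the region (\ref{domain}), we have $|\Lambda|\ge1-c\lambda^2/8$. So, for $\phi=\phi_*$, formula (\ref{mn}) implies
\begin{equation}\label{ratio}
\Lambda=\lim_{n\to\infty}m_{n+1}/m_n,\qquad|\Lambda|=\lim_{n\to\infty}|m_n|^{1/n}.
\end{equation}

\begin{lemma}\label{ward}
For $\delta$ sufficiently small, $0<\lambda<\delta$, and real $E$ with $|E-E_0|<\delta$, we have the following.
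\begin{enumerate}
\item The function $\Lambda$ is even in $\kappa$, and $\Lambda(E,E,0)=1$.
\item The numbers
\[
\tau(E)=-i\,\partial_\zeta\Lambda(E,E,0),\qquad\sd(E)=-\tfrac12\,\partial_\kappa^2\Lambda(E,E,0)
\]
are strictly positive. The functions $\tau$ and $\lambda^2\sd$ are holomorphic in $(\lambda,E)$ near $(0,E_0)$. At $\lambda=0$ they equal $1/v_0$ and $D_0/v_0$, respectively.
\item For $E'$ and $E''$ close to $E$, and for small $\eta>0$,
\begin{equation}\label{inside}
|\Lambda(E'+i\eta,E''-i\eta,0)|\le1-\tau(E)\,\eta .
\end{equation}
\end{enumerate}
\end{lemma}

\pf

\noindent
1. By (H3), the law of $H$ is invariant under the reflection $z\mapsto1-z$. So $m_n(\zeta,\zeta',\kappa)$ for $\phi_*$ equals $e^{i\kappa}m_n(\zeta,\zeta',-\kappa)$ for the reflection of $\phi_*$. This holds first for $\im\zeta>0>\im\zeta'$ and then by analytic continuation. We apply (\ref{mn}) to both sides. Since the left side is not of the size of the error term, both coefficients $\sa$ are nonzero, and $\Lambda$ is even in $\kappa$.

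For $\eta>0$, the resolvent identity gives
\begin{equation}\label{wardid}
\sum_nm_n(E+i\eta,E-i\eta,0)=\E\|G(E+i\eta)\phi\|^2=\frac1\eta\,\im\E\langle\phi,G(E+i\eta)\phi\rangle .
\end{equation}
We take $\phi=\phi_*$. The sum converges, so $|\Lambda(E+i\eta,E-i\eta,0)|<1$, and by (\ref{mn}) the sum equals $\sa/(1-\Lambda)+\mathcal O(1)$. The right side of (\ref{wardid}) is unbounded as $\eta\to0$, because $\rho_{\phi_*}(E)>0$. Hence $\Lambda(E,E,0)=1$.

\smallskip\noindent
2. Differentiating the last identity in $E$ gives $\partial_{\zeta'}\Lambda=-\partial_\zeta\Lambda$ at $(E,E,0)$. From the definition of $m_n$ and (\ref{ratio}), we also have
\[
\overline{\Lambda(\zeta,\zeta',\kappa)}=\Lambda(\bar\zeta',\bar\zeta,-\bar\kappa).
\]
These two facts show that $\tau$ and $\sd$ are real. In terms of $\mu$, we have $\tau=-i\partial_\nu\mu$ and $\lambda^2\sd=-\frac12\partial_\varkappa^2\mu$, evaluated at $\nu=\varkappa=0$. So both are holomorphic in $(\lambda,E)$. First and second order perturbation theory for (\ref{boltz}) give
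\[
-i\partial_\nu\mu(0,E,0,0)=\int\partial_EK\,dp,\qquad
-\tfrac12\partial_\varkappa^2\mu(0,E,0,0)=\langle\partial_pK,(-\cQ_E)^{-1}\partial_pK\rangle .
\]
By (\ref{D0}), these are $1/v_0$ and $D_0/v_0$. They are positive, and so are $\tau$ and $\sd$ for small $\delta$.

\smallskip\noindent
3. The Cauchy--Schwarz inequality gives $|m_n(\zeta,\zeta',0)|^2\le m_n(\zeta,\bar\zeta,0)\,m_n(\bar\zeta',\zeta',0)$. By (\ref{ratio}), the same inequality holds for $|\Lambda|$. Since
\[
\Lambda(E'+i\eta,E'-i\eta,0)=1-2\tau(E')\eta+\mathcal O(\eta^2),
\]
and likewise for $E''$, we obtain (\ref{inside}). $\Box$

\medskip
We define
\begin{equation}\label{vD}
v=1/\tau,\qquad D=\sd/\tau .
\end{equation}
By (\ref{ratio}), the definitions made near different energies $E_0$ agree on overlaps. Part 3 of Theorem \ref{main} follows from part 2 of Lemma \ref{ward}.

\medskip\noindent
{\bf Proof of Theorem \ref{pole}.} We choose $E_0$ with $|E_1-E_0|<\delta$. By evenness, $\Lambda(\zeta,\zeta',\kappa)=\Lambda(\zeta,\zeta',0)+\mathcal O(|\kappa|^2)$. With (\ref{inside}), this shows that $|e^{i\xi}\Lambda|<1$ in the region described in the theorem, if $\epsilon$ is small. We sum (\ref{mn}) and find
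\begin{equation}\label{geom}
\sum_ne^{i\xi n}m_n=\frac{\sa}{1-e^{i\xi}\Lambda}+M_1,
\end{equation}
where $M_1$ is holomorphic near $(E_1,E_1,0,0)$. When $\zeta'=\bar\zeta$ and $\kappa,\xi$ are imaginary, the integrand in (\ref{M}) is nonnegative, so (\ref{M}) converges and equals (\ref{geom}). The Cauchy--Schwarz inequality then gives absolute convergence in general, and again $M$ equals (\ref{geom}).

Since $\partial_\zeta\Lambda(E_1,E_1,0)=i\tau\ne0$, the equation $e^{i\xi}\Lambda=1$ has a unique solution $\zeta=\zeta_*(\zeta',\kappa,\xi)$ near $E_1$. It is holomorphic, it is even in $\kappa$, and $\zeta_*(\zeta',0,0)=\zeta'$. Its Taylor expansion, computed from
\[
i\xi+i\tau(\zeta_*-\zeta')-\sd\,\kappa^2=\mathcal O(|\xi|^2+|\kappa|^4),
\]
is (\ref{zstar}). The function $1-e^{i\xi}\Lambda$ is the product of $\zeta-\zeta_*$ and a holomorphic function without zeros. Taking the residue in $\zeta$ in (\ref{geom}) gives (\ref{poleformula}).

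To identify $N$, we take $\zeta=E+i\eta$, $\zeta'=\bar\zeta$, and $\kappa=\xi=0$. We multiply (\ref{poleformula}) by $2i\eta$ and let $\eta\to0$. By (\ref{wardid}), we get $N(E,0,0)=2\pi i\rho_\phi(E)$. $\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{kubo}.} By Theorem \ref{pole},
\[
\lim_{\eta\downarrow0}\eta\,M(E+i\eta,E-i\eta,\sqrt\eta\,\kappa_1,0)=\frac{2\pi\rho_\phi(E)}{2+D(E)\kappa_1^2},
\]
uniformly for $\kappa_1$ in a small complex disc. So the second derivatives at $\kappa_1=0$ converge, which is the claim. $\Box$

\section{The Long-Time Limit}

We now prove part 2 of Theorem \ref{main}. The coupling $\lambda$ is fixed, and all constants are uniform in $\omega$. We use two standard consequences of the fact that the velocities $i[H,y]=2(p_y+Bx)$ and $i[H,z]=2p_z$ are bounded relative to $(H+C)^{1/2}$. The first is the ballistic bound \cite{RS},
\begin{equation}\label{ballistic}
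\|z\,e^{-isH}\phi\|\le C(1+|s|).
\end{equation}
The second follows from the Helffer--Sj\"ostrand formula: for $g\in C_0^\infty(\R)$,
\begin{equation}\label{comm}
\|[g(H),y]\|+\|[g(H),z]\|\le C_g .
\end{equation}

\step{STEP 1: Reduction to a Small Energy Interval}

We choose finitely many real $g_j\in C_0^\infty(\R)$ with $\sum g_j^2=1$ on $\Delta$, each supported in an interval on which Theorem \ref{pole} applies. Let $\psi_t^j=g_j(H)\psi_t$. For real $\xi_1,\kappa_1$, let $O_t=\exp(i\xi_1y/t+i\kappa_1z/\sqrt t)$. By (\ref{comm}), we have $\|[g_j(H),O_t]\|=\mathcal O(t^{-1/2})$, and therefore
\[
\langle\psi_t,O_t\psi_t\rangle=\sum_j\langle\psi_t^j,O_t\psi_t^j\rangle+\mathcal O(t^{-1/2}).
\]
In the same way,
\[
\|z\psi_t\|^2=\sum_j\|z\psi_t^j\|^2+\mathcal O\Big(1+\sum_j\|z\psi_t^j\|\Big).
\]
By L\'evy's continuity theorem, it suffices to prove (\ref{clt}) and (\ref{rough}) for each function $g_j\chi$. So we assume that $\chi$ is supported in the interval $|E-E_1|\le\epsilon$ of Theorem \ref{pole}.

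\step{STEP 2: The Outgoing Wave}

Let $\hat\chi(s)=(2\pi)^{-1}\int\chi(E)e^{iEs}dE$ and $\eta=1/t$. We define
\[
\tilde\psi_t=\frac1{2\pi i}\int\chi(E)\,e^{-i(E+i\eta)t}\,G(E+i\eta)\phi\,dE
=\int_{-t}^\infty\hat\chi(s)\,e^{-s/t}\,e^{-i(t+s)H}\phi\,ds .
\]
The function $\psi_t$ is given by the last integral taken over $\R$ and without the factor $e^{-s/t}$. We have $|1_{s>-t}e^{-s/t}-1|\le3|s|/t$, and $\hat\chi$ decays rapidly. Using (\ref{ballistic}), we obtain
\[
\|\psi_t-\tilde\psi_t\|=\mathcal O(t^{-1}),\qquad\|z(\psi_t-\tilde\psi_t)\|=\mathcal O(1).
\]
So we may replace $\psi_t$ by $\tilde\psi_t$ in (\ref{clt}) and (\ref{rough}). We may also replace $y/t$ by $[y]/t$.

\step{STEP 3: The Contribution of the Pole}

Let $\xi=\xi_1/t$ and $\kappa=\kappa_1/\sqrt t$, where $(\xi_1,\kappa_1)$ now lies in a small complex polydisc about zero, independent of $t$. Theorem \ref{pole} justifies Fubini's theorem, and we have
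\begin{align*}
\mathcal F_t(\xi_1,\kappa_1)&\equiv\E\int e^{i\xi[y]+i\kappa z}|\tilde\psi_t|^2\,d\mathbf r\\
&=\frac{e^2}{4\pi^2}\iint\chi(E)\overline{\chi(E')}\,e^{-i(E-E')t}\,M(E+i\eta,E'-i\eta,\kappa,\xi)\,dE\,dE' .
\end{align*}
One integration by parts in $E$ shows that $M_{\rm reg}$ contributes $\mathcal O(t^{-1})$. In the pole term, the numerator is independent of $E$ and equals $2\pi i\rho_\phi(E')+\mathcal O(t^{-1/2})$. The denominator is $E-\sigma$, where, by (\ref{zstar}),
\begin{equation}\label{sigma}
\sigma=E'-\frac1t\big(2i+v(E')\xi_1+iD(E')\kappa_1^2\big)+\mathcal O(t^{-2}).
\end{equation}
If the polydisc is small and $t$ is large, then $\im\sigma<0$ and $|\sigma-E'|\le3/t$. We write $(E-\sigma)^{-1}=-i\int_0^\infty e^{i(E-\sigma)s}ds$ and find
\begin{align*}
\int\frac{\chi(E)\,e^{-iEt}}{E-\sigma}\,dE&=-2\pi i\,e^{-i\sigma t}\int_{-t}^\infty\hat\chi(s)\,e^{-i\sigma s}\,ds\\
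&=-2\pi i\,e^{-i\sigma t}\big(\chi(E')+\mathcal O(t^{-1})\big).
\end{align*}
In the last step, we used the bound $|e^{-i(\sigma-E')s}-1|\le C|s|/t$, valid for $s\ge-t$. Inserting (\ref{sigma}), we conclude that
\begin{equation}\label{final}
\mathcal F_t(\xi_1,\kappa_1)=\int|\chi(E')|^2\rho_\phi(E')\,e^{iv(E')\xi_1-D(E')\kappa_1^2}\,dE'+\mathcal O(t^{-1/2}),
\end{equation}
uniformly on the polydisc.

The function $\mathcal F_t$ is the Fourier--Laplace transform of the distribution of $([y]/t,z/\sqrt t)$ under $\E|\tilde\psi_t|^2$. By (\ref{final}), these distributions have uniformly bounded exponential moments, so they are tight. Every limit point has a transform that is analytic in a tube around $\R^2$ and agrees near zero with the integral in (\ref{final}). This determines the limit and proves (\ref{clt}). By Cauchy's formula, $-\partial_{\kappa_1}^2\mathcal F_t(0,0)=t^{-1}\E\|z\tilde\psi_t\|^2$ converges as well, and its limit is the right side of (\ref{rough}). This completes the proof of Theorem \ref{main}. $\Box$

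\section{Appendix 1: The Resolvent of the Unperturbed Operator}

We prove Proposition \ref{free}. The Fourier transform in $y$ and the Bloch--Floquet transform in $z$ reduce $H_0$ to the operators
\[
h(k,p)=h_\perp(k)+(p_z+p)^2+W(z)\qquad\mbox{on }L^2(\R_+\times\R/\Z),
\]
with eigenvalues $\varepsilon_l(k)+\se_{l'}(p)$. By (H1), those with $(l,l')\ne(0,0)$ lie above $\cG$. Let $\Pi(k,p)$ be the projection for the simple eigenvalue $\varepsilon_0(k)+\se_0(p)$. By (\ref{chiral}), the solution $K(\zeta,p)$ of (\ref{K}) is holomorphic for $\zeta$ near $E_0$ and $p$ near the real axis. For real $p$, its imaginary part has the sign of $\im\zeta$. We define
\begin{equation}\label{r}
r(\zeta,k,p)=(h(k,p)-\zeta)^{-1}-\frac{\Pi(K,p)}{\varepsilon_0'(K)\,(k-K)},\qquad K=K(\zeta,p).
\end{equation}

\noindent
1. We claim that, for some $\beta>0$, the function $r$ is holomorphic and bounded for $|\im k|<3\beta$, $|\im p|<3\beta$, and $\zeta$ near $E_0$. Since $p\mapsto p+2\pi$ acts by a unitary conjugation, we may restrict the real part of $p$ to a compact interval.

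In a small complex neighborhood of the curve $k=K(E_0,p)$, the resolvent is the sum of a holomorphic function and
\[
\frac{\Pi(k,p)}{\varepsilon_0(k)+\se_0(p)-\zeta}.
\]
This term has a simple pole at $k=K(\zeta,p)$, which the subtraction in (\ref{r}) removes.

For real $(k,p)$ outside that neighborhood, the distance from $E_0$ to the spectrum of $h(k,p)$ is bounded below. This is uniform in $k$, because $\varepsilon_0(k)+\se_0(p)$ tends to $B+\se_0(p)\le B+\se_+<E_0$ as $k\to-\infty$, and to $+\infty$ as $k\to+\infty$. For real $\theta,\theta'$, we have
\[
h(k+i\theta,p+i\theta')-h(k,p)=2i\theta(k+Bx)+2i\theta'(p_z+p)-\theta^2-\theta'^2 .
\]
The operators $k+Bx$ and $p_z+p$ are bounded relative to $(h(k,p)+\|W\|_\infty+1)^{1/2}$, uniformly in $(k,p)$. So the resolvent stays bounded for small $\theta$, $\theta'$, and $\zeta-E_0$. The second term in (\ref{r}) is bounded there too. This proves the claim.

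\smallskip\noindent
2. Let $\mathsf R$ be the operator on $L^2(\R^3_+)$ with fibers $r$. Conjugation by $e^{i\kappa z}$ shifts $p$, and conjugation by $e^{\pm2\beta y}$ shifts $k$ by an imaginary amount. By part 1, the blocks of $e^{-i\kappa z}\mathsf Re^{i\kappa z}$ are holomorphic in $(\zeta,\kappa)$ and are bounded by $Ce^{-2\beta|n-m|}$. The operators $K$, $\Phi$, and $\tilde\Phi$ are holomorphic in $(\zeta,\kappa)$ because $\varphi(\cdot\,;k)$ and $b_p$ are analytic. We shrink $\mathcal D$ so that $|\im K(\zeta,p+\kappa)|\le\beta/8$ for real $p$.

\smallskip\noindent
3. For $\im\zeta>0$, the subtracted term in (\ref{r}) has the following kernel in the variable $y$:
\begin{equation}\label{kernel}
i\,1_{y>y'}\,e^{iK(y-y')}\,\varepsilon_0'(K)^{-1}\,\Pi(K,p).
\end{equation}
By (\ref{Phip}), its block $(n,m)$ is $i\Phi e^{iK(n-m)}\tilde\Phi$ for $m<n$, and it is zero for $m>n$. The diagonal block is bounded and holomorphic. We add it to the diagonal block of $\mathsf R$ and obtain (\ref{freebounds}) and (\ref{G0}).

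For real $\zeta$ and $\kappa=0$, the operator $\mathsf R$ is self-adjoint. The difference between (\ref{kernel}) and its adjoint is the same expression without the factor $1_{y>y'}$. This proves (\ref{optical}). Finally, the normalization of $\varphi$ and $b_p$ gives $\Phi^*\Phi=1/\varepsilon_0'(K)=\partial_EK$. $\Box$

\section{Appendix 2: Estimates for the Weighted Norm}

We prove Lemma \ref{lemnorm}. Let $\gamma(m,n)=e^{\alpha(m_--n_+)}$. Since the rows are independent, we have $\E_I\E_{I'}=\E_{I\cap I'}$. We write $\E_{\le n}$ for $\E_{(-\infty,n]}$, and $\|\cdot\|_\infty$ for the supremum over $\omega$ of the operator norm.

\smallskip\noindent
1. Recall that $\beta/8=4\alpha$. If $F$ is quasi-local, then
\[
d_{m,n}(F)\le\|F-\E_{(m,\infty)}F\|_\infty\le C[F]\,e^{-4\alpha m_-},
\]
so $\tn F\le C[F]$. If $\tn F=0$, then $\E_{\le n}F=\E F=0$ for all $n$, and hence $F=0$. So (\ref{norm}) is a norm.

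\smallskip\noindent
2. We have $d_{m,n}(F\circ S)=d_{m-1,n-1}(F)$. Since $m\le n$, either $m\le0$ or $n\ge1$. In both cases $\gamma(m,n)\le e^{-\alpha}\gamma(m-1,n-1)$. This proves the first statement.

\smallskip\noindent
3. Suppose that $A$ depends only on the rows in $(-r,r]$, with $r\ge0$. Given $m\le n$, let $n'=\max(n,r)$, so that $0\le n'\le n_++r$. Then
\[
\E_{\le n}(AF)=\E_{\le n}(A\,\E_{\le n'}F),\qquad
\|\E_{\le n'}F\|_\infty\le\|\E F\|+d_{n',n'}(F)\le e^{\alpha n'}\tn F .
\]
In particular, $\|\E(AF)\|\le e^{\alpha r}\|A\|_\infty\tn F$. If $m>-r$, then $m_-\le r$, and the same bound gives
\[
\gamma(m,n)\,d_{m,n}(AF)\le2\gamma(m,n)\,e^{\alpha n'}\|A\|_\infty\tn F\le2e^{2\alpha r}\|A\|_\infty\tn F .
\]
If $m\le-r$, then $(m,n']$ contains $(-r,r]$, so $\E_{(m,n]}(AF)=\E_{\le n}(A\,\E_{(m,n']}F)$. Hence $d_{m,n}(AF)\le\|A\|_\infty d_{m,n'}(F)$, and
\[
\gamma(m,n)\,d_{m,n}(AF)\le e^{\alpha r}\|A\|_\infty\,\gamma(m,n')\,d_{m,n'}(F)\le e^{\alpha r}\|A\|_\infty\tn F .
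\]
Altogether, we have $\tn{AF}\le3e^{2\alpha r}\|A\|_\infty\tn F$.

\smallskip\noindent
4. A general quasi-local $A$ is the uniformly convergent sum of $A_0=\E A$ and the functions
\[
A_r=\E_{(-r,r]}A-\E_{(-r+1,r-1]}A,\qquad\|A_r\|_\infty\le C[A]\,e^{-4\alpha r},\qquad r\ge1 .
\]
Each $d_{m,n}$ is continuous under uniform convergence, so we may sum the bounds of part 3 over $r$. This gives $\tn{AF}\le C[A]\,\tn F$. The proof for $FA$ is the same. $\Box$

\end{document}
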